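\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{thma}{Theorem A}
\newtheorem*{corb}{Corollary B}
\newtheorem*{thmc}{Theorem C}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\labelenumi}{(\roman{enumi})}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\bR}{\mathbf R}
\newcommand{\bF}{\mathbf F}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\GTOP}{\mathrm{G}/\mathrm{TOP}}
\DeclareMathOperator{\ARF}{ARF}
\DeclareMathOperator{\Wh}{Wh}

\begin{document}

\title{Oozing of Arf Invariants for Finite Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a finite group. Arf invariants of codimension $j$ enter the surgery obstructions of closed oriented manifolds with fundamental group $G$ through a homomorphism $\kappa^h_j\colon H_j(G;\bF_2)\to L^h_{j+2}(\bZ G)$. We determine all the sequences which occur as the ranks of these homomorphisms for $j\geq 4$. Only finitely many codimensions contribute for each $G$, but for every $l\geq 2$ there is an explicit metabelian $2$-group for which the last one is exactly $2^l$. It follows that closed manifold surgery obstructions cannot be detected on subquotients with a bounded number of generators. The construction also shows that, at every prime $p$, the nilpotent classes in the mod $p$ cohomology of finite $p$-groups have unbounded nilpotency degree.
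\end{abstract}

\maketitle

\section{Introduction}\label{one}

This note concerns the homomorphisms
$$\kappa^h_j(G)\colon H_j(G;\bF_2)\to L^h_{j+2}(\bZ G)_{(2)},$$
where $G$ is a finite group and $\bZ G$ has the involution $g\mapsto g^{-1}$. They are the components of the surgery assembly map which come from the Arf invariant, and they are natural in $G$. A degree one normal map $f\colon N\to M$ of closed oriented manifolds has classes $\ARF_j(f)\in H_j(M;\bF_2)$, which record its Arf invariants in codimension $j$. By the formulas of Wall \cite{wall} and Taylor--Williams \cite{tw}, these classes enter the obstruction $\sigma^h(f)$ to surgery up to homotopy equivalence through the maps $\kappa_j^h(\pi_1M)$. The \emph{oozing problem} asks which codimensions really contribute.

Examples of Morgan--Pardon and of Cappell--Shaneson \cite{cs} show that codimensions $2$ and $3$ do, and the Oozing Conjecture predicted that $\kappa_j^h=0$ for $j\geq 4$ (see \cite[\S 1]{hu} for the history). Hambleton, Milgram, Taylor and Williams \cite{hmtw} proved this when $j$ is not a power of $2$, and showed that the remaining maps factor through $\kappa_4^h$. Recently Hambleton and \"Unl\"u \cite{hu} expressed $\kappa^h_4$ in terms of group homology, and found a group of order $2^{14}$ for which it is non-zero. They ask for further examples and for a systematic way to produce them \cite[\S 5]{hu}.

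\smallskip
Let $d_j(G)$ denote the dimension over $\bF_2$ of the image of $\kappa_j^h(G)$. Our main result lists the possible values of these numbers in the range of the conjecture.

\begin{thma}
A sequence $(d_j)_{j\geq 4}$ of non-negative integers has the form $(d_j(G))_{j\geq 4}$ for some finite group $G$ if and only if
\begin{enumerate}
\item $d_j=0$ unless $j$ is a power of $2$,
\item $d_4\geq d_8\geq d_{16}\geq\cdots$, and
\item $d_j=0$ for all sufficiently large $j$.
\end{enumerate}
Every such sequence is realized by an extension of one elementary abelian $2$-group by another. Moreover, if $S$ is a Sylow $2$-subgroup of a finite group $G$, then $\kappa^h_j(G)=0$ for all $j\geq 4$ with $4j>|S|$.
\end{thma}

The necessity of (i) and (ii) comes from \cite{hmtw}. The new statements are the realization and the vanishing bound. In particular, there is no bound on the contributing codimensions which is independent of $G$.

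The existence of non-trivial Arf invariant problems in every codimension $2^l$ is asserted in the introduction of \cite{hu}, in a corollary to the example mentioned above. For surgery up to homotopy equivalence, Theorem A shows that this cannot follow from one group, or from any finite list of groups. A group of order $2^{14}$, for instance, has $\kappa_j^h=0$ for all $j>2^{12}$. An infinite family is required, and we construct one in Section \ref{three}.

\smallskip
The projective $L$-groups of a finite $2$-group are detected on subquotients which are abelian or generated by two elements (see Hambleton--Taylor--Williams \cite{htw}). No statement of this kind holds for $\sigma^h(f)$. If $Q$ is a quotient of a subgroup $K\subseteq\pi_1M$, the \emph{obstruction of $f$ over $Q$} means the image in $L^h_n(\bZ Q)$ of the surgery obstruction of the covering of $f$ belonging to $K$.

\begin{corb}
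Let $l\geq 2$, and let $n>2^l$ with $n\equiv 2 \pmod 4$. There is a degree one normal map $f\colon N\to M$ of closed oriented topological $n$-manifolds, with $\pi_1M$ a finite $2$-group, such that
\begin{enumerate}
\item $f$ is not normally cobordant to a homotopy equivalence,
\item $\ARF_j(f)=0$ for every $j\neq 2^l$, and
\item the obstruction of $f$ vanishes over every abelian subquotient of $\pi_1M$, and over every subquotient with $r$ generators if $r(2^r+1)\leq l$.
\end{enumerate}
\end{corb}

The results of \cite{hmtw} and \cite{hu} turn Theorem A into a question about the powers of certain nilpotent classes in group cohomology. Our answer to that question has a version at every prime.

\begin{thmc}
For every prime $p$ and every $l\geq 1$, there is a finite metabelian $p$-group $\pi$ and a class $u\in H^2(\pi;\bF_p)$ such that
$$u^{p^l}=0,\qquad\text{and}\qquad u^k\neq 0\quad\text{whenever } 2k\leq p^l.$$
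\end{thmc}

For $p=2$, nilpotent classes of arbitrarily large nilpotency degree were found by Avrunin and Carlson \cite{ac}. For odd $p$, Minh \cite{minh2} gave a nilpotent class with non-zero $p$-th power; we know of no earlier proof that the degree is unbounded. Large nilpotency degree alone does not suffice for Theorem A. The class $u$ must also come from a character which is trivial on every element conjugate to its inverse.

This last condition involves only two elements at a time. We start with a large elementary abelian group $V$, and impose the condition over each subgroup of rank two, by extending $V$ by a module induced from that subgroup. In low degrees the reduced cohomology of the kernel is then induced from proper subgroups of $V$, and so it cannot kill any class in $H^*(V)$. Sums of induced modules are used in a similar way to construct flat manifolds (see Auslander--Kuranishi \cite{ak} and Vasquez \cite{vasquez}), and the last step is a form of the localization argument of Borel and Quillen \cite{quillen}.

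\section{The Arf invariant homomorphisms}\label{two}

In this section $\pi$ is a finite $2$-group, and homology and cohomology have coefficients in $\bF_2$ unless others are shown. The $L$-groups of $\bZ\pi$ are finitely generated and have no odd torsion, so nothing is lost by localizing them at $2$.

Let $f\colon N\to M$ be a degree one normal map of closed oriented topological $n$-manifolds, classified by $\hat f\colon M\to \GTOP$. Suppose that $\pi_1M=\pi$, and let $\phi\colon M\to B\pi$ classify the universal covering. Write $v_M$ for the total Wu class of $M$, and $k=k_2+k_6+\cdots\in H^*(\GTOP)$ for the total Kervaire class. Then $\ARF_j(f)$ is defined as the component in $H_j(M)$ of
$$\ARF(f)=(v_M^2\cup \hat f^*k)\cap[M].$$
For $n\equiv 2\pmod 4$, the formula of \cite{wall}, \cite{tw} and \cite[Theorem A]{hmtw} reads
\begin{equation}\label{formula}
\sigma^h(f)=\sum_{j\equiv 0\ (4)}\kappa_j^h\bigl(\phi_*\ARF_j(f)\bigr).
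\end{equation}

We need three maps to describe $\kappa^h_j$. Let $s\colon H_{2i}(\pi)\to H_i(\pi)$ be the dual of the squaring map in cohomology. Let
$$\beta\colon H_2(\pi)\to {}_2\pi^{\ab}=\{g\in\pi^{\ab}\mid g^2=1\}$$
be the integral Bockstein. Finally, the integral logarithm of Oliver \cite[Theorem 2]{oliver} gives an exact sequence
\begin{equation}\label{log}
0\to \Wh'(\widehat\bZ_2\pi)\to \overline I\xrightarrow{\ \omega\ }\pi^{\ab}\to 0.
\end{equation}
Here $\overline I$ is the group of elements of augmentation zero in the free $\widehat\bZ_2$-module on the conjugacy classes $(g)$ of $\pi$, and $\omega(\sum a_g(g))=\prod g^{a_g}$. The involution $g\mapsto g^{-1}$ acts on this sequence, and we let
$$\delta\colon {}_2\pi^{\ab}=\widehat H^0(\bZ/2;\pi^{\ab})\to\widehat H^1(\bZ/2;\Wh'(\widehat\bZ_2\pi))$$
be the coboundary in Tate cohomology.

\begin{theorem}[{\cite[Theorem A]{hmtw}, \cite[Theorems A, B and E]{hu}}]\label{known}
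Let $\pi$ be a finite $2$-group.
\begin{enumerate}
\item If $j\geq 4$ is not a power of $2$, then $\kappa^h_j(\pi)=0$.
\item For $l\geq 2$ we have $\kappa^h_{2^l}(\pi)=\kappa_4^h(\pi)\circ s^{l-2}$.
\item The kernel of $\kappa^h_4(\pi)$ is the kernel of $\lambda_4=\delta\circ\beta\circ s$.
\end{enumerate}
\end{theorem}

Since \cite[Theorem E]{hu} is phrased as a criterion for non-vanishing, we indicate how part (iii) is read off from that paper. Let $\kappa_4'$ be the weakly simple version of $\kappa^h_4$. The two maps have the same kernel, because $L_2'(\bZ\pi)\to L_2^h(\bZ\pi)$ is injective. The image of $\kappa_4'$ is detected in $L_2'(\widehat\bZ_2\pi)\oplus L_2'(\bZ\pi^{\ab})$ by \cite[Theorem B]{hu}, and the second component is zero by naturality and \cite[Theorem A]{hu}. By the diagram displayed after \cite[Theorem E]{hu}, the first component is $\lambda_4$ followed by an injection.

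\smallskip
It is convenient to dualize this result. For a finite group $G$, a prime $p$ and a character $\chi\colon G\to\bQ/\bZ$, let
$$c(\chi)\in H^2(G;\bF_p)$$
be the reduction of the image of $\chi$ under $H^1(G;\bQ/\bZ)\cong H^2(G;\bZ)$. This is the mod $p$ Chern class of $\chi$. It is additive in $\chi$, and so vanishes on characters divisible by $p$. We regard each $y\in H^1(G;\bF_p)$ as a character by identifying $\bF_p$ with $\frac1p\bZ/\bZ$. Then $c(y)$ is the Bockstein of $y$, which is $y^2$ when $p=2$.

Call an element of $\pi$ \emph{real} if it is conjugate to its inverse, and define a subspace of $H^2(\pi)$ by
$$W(\pi)=\{c(\chi)\mid \chi(g)=0\text{ for all real } g\in\pi\}.$$

\begin{proposition}\label{dual}
Let $l\geq 2$ and $z\in H_{2^l}(\pi)$. Then $\kappa^h_{2^l}(z)=0$ if and only if $\la w^{2^{l-1}},z\ra=0$ for all $w\in W(\pi)$. Consequently
$$d_{2^l}(\pi)=\dim\,\{w^{2^{l-1}}\mid w\in W(\pi)\}.$$
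\end{proposition}

\begin{proof}
The fixed submodule of $\overline I$ is spanned by the elements $(g)+(g^{-1})-2(1)$, together with the elements $(g)-(1)$ for $g$ real. The map $\omega$ kills those of the first kind. By the Tate cohomology sequence of \eqref{log}, the kernel of $\delta$ is therefore the subgroup $R\subseteq{}_2\pi^{\ab}$ generated by the images of the real elements (compare \cite[Prop.~13]{oliver}).

Next let $\xi\in H_2(\pi)$, and let $\chi$ be any character. Represent $\xi$ by an integral chain $\tilde\xi$ with $\partial\tilde\xi=2\eta$, so that $\eta$ represents $\beta(\xi)$. Lift $\chi$ to a rational $1$-cochain $\tilde\chi$. Its coboundary is an integral cocycle representing $c(\chi)$, and takes the value $2\tilde\chi(\eta)$ on $\tilde\xi$. Hence $\la c(\chi),\xi\ra=0$ if and only if $\chi(\beta(\xi))=0$.

An element of $\pi^{\ab}$ lies in $R$ precisely when every character vanishing on $R$ vanishes on it. So $\delta\beta(\xi)=0$ if and only if $\xi$ annihilates $W(\pi)$. Now take $\xi=s^{l-1}(z)$, use $\la w,s^{l-1}z\ra=\la w^{2^{l-1}},z\ra$, and apply Theorem \ref{known}.
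\end{proof}

\begin{lemma}\label{formal}
Let $\pi$ and $\pi'$ be finite $2$-groups.
\begin{enumerate}
\item Restriction to a subgroup $K\subseteq\pi$ maps $W(\pi)$ into $W(K)$.
\item If $\pi$ is abelian, then $W(\pi)=0$.
\item $d_j(\pi\times\pi')=d_j(\pi)+d_j(\pi')$ for all $j\geq 4$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) An element which is real in $K$ is real in $\pi$.

(ii) The real elements form the kernel of $g\mapsto g^2$. A character $\chi$ which vanishes on them has the form $\chi(g)=\psi(g^2)$ for a character $\psi$ of the subgroup of squares. After extending $\psi$ to $\pi$ we have $\chi=2\psi$, and so $c(\chi)=0$.

(iii) An element $(g,g')$ is real if and only if $g$ and $g'$ are real. Hence $W(\pi\times\pi')=W(\pi)\oplus W(\pi')$. Squaring is additive, and $H^j(\pi)\oplus H^j(\pi')$ injects into $H^j(\pi\times\pi')$ for $j>0$. The claim follows from Proposition \ref{dual} and Theorem \ref{known}(i).
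\end{proof}

\section{Extensions of elementary abelian groups}\label{three}

In this section $p$ is any prime, and cohomology has coefficients in $\bF_p$. All of our upper bounds come from the following lemma. It is close to a theorem of Minh \cite{minh1} on essential classes, but it needs a hypothesis on only $p+1$ subgroups.

\begin{lemma}\label{norm}
Let $G$ be a finite group, let $w=c(\chi)$ for a character $\chi$ of $G$, and let $q\geq 1$ be a power of $p$. Suppose that $Y\subseteq H^1(G)$ is a two-dimensional subspace, and that $w^q$ restricts to zero on $\ker y$ for every non-zero $y\in Y$. Then $w^{pq}=0$.
\end{lemma}

\begin{proof}
Fix a non-zero $y\in Y$, and put $K=\ker y$. We use the Evens norm
$$\mathcal N\colon H^{2i}(K)\to H^{2ip}(G).$$
It is multiplicative and sends $0$ to $0$ (see \cite[Chap.~6]{evens2}). It also sends the Chern class of a character of $K$ to the top Chern class of the induced representation \cite{evens1}. The representation induced from $\chi|_K$ is the sum of the characters $\chi+ay$, for $a\in\bF_p$. Therefore
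$$\mathcal N(w|_K)=\prod_{a\in\bF_p}\bigl(w+a\,c(y)\bigr)=w^p-c(y)^{p-1}w.$$
Since $\mathcal N(w|_K)^q=\mathcal N(w^q|_K)=0$, we obtain
\begin{equation}\label{relation}
w^{pq}=c(y)^{(p-1)q}\,w^q.
\end{equation}

Choose a basis $y_1,y_2$ of $Y$. The sum $\sum_{a\in\bF_p}a^i$ is $0$ for $0\leq i<p-1$, and is $-1$ for $i=p-1$. The binomial theorem gives
$$c(y_2)^{p-1}+\sum_{a\in\bF_p}c(y_1+ay_2)^{p-1}=0.$$
Add the relations \eqref{relation} for the $p+1$ elements $y_2$ and $y_1+ay_2$. The left side is $(p+1)w^{pq}=w^{pq}$, and the right side is zero because the $q$-th power map is additive.
\end{proof}

We now define the groups. Fix $l\geq 1$, and put
$$E=(\bZ/p)^{l+1},\qquad \widetilde V=\bZ/p^2\times E,\qquad V=\widetilde V/p\widetilde V=\bZ/p\times E.$$
Let $x\colon V\to\bF_p$ be the first coordinate, and let $\tau=(p,0)\in\widetilde V$. Form the $V$-set
$$\Omega=\coprod_{H\subseteq V,\ |H|=p^2}V/H.$$
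Since $V$ has rank $l+2$, every orbit in $\Omega$ has exactly $p^l$ points. Let $A$ be the module of all functions $\Omega\to\bF_p$, and let $\mathbf 1\in A$ be the constant function with value $1$. The group $\widetilde V$ acts on $A$ through $V$, and $(-\mathbf 1,\tau)$ is a central element of order $p$ in $A\rtimes\widetilde V$. We define
$$\pi(p,l)=(A\rtimes\widetilde V)\big/\la(-\mathbf 1,\tau)\ra.$$
For the rest of this section write $\pi=\pi(p,l)$. There is an extension
\begin{equation}\label{extension}
1\to A\to\pi\to V\to 1
\end{equation}
with $A$ and $V$ elementary abelian. For a subgroup $U\subseteq V$, let $\pi_U$ denote its inverse image in $\pi$. We also write $x$ for the composite $\pi\to V\to\bF_p$, and we set $u=c(x)\in H^2(\pi)$.

\begin{lemma}\label{lift}
If $H\subseteq V$ has order $p^2$, then the restriction of $x$ to $\pi_H$ lifts to a homomorphism $x_H\colon\pi_H\to\bZ/p^2$.
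\end{lemma}

\begin{proof}
Let $\widetilde H$ be the inverse image of $H$ in $\widetilde V$, and let $t\colon\widetilde V\to\bZ/p^2$ be the first coordinate. Evaluation at the identity coset in $V/H\subseteq\Omega$ is an $H$-invariant homomorphism $\varepsilon\colon A\to\bF_p$, with $\varepsilon(\mathbf 1)=1$. Hence
$$(a,v)\mapsto p\,\varepsilon(a)+t(v)$$
is a homomorphism $A\rtimes\widetilde H\to\bZ/p^2$. It sends $(-\mathbf 1,\tau)$ to $-p+p=0$, and its reduction mod $p$ is $x$.
\end{proof}

\begin{lemma}\label{inflation}
The inflation $H^i(V)\to H^i(\pi)$ is injective for $i\leq p^l$.
\end{lemma}

\begin{proof}
Consider the Lyndon--Hochschild--Serre spectral sequence
$$E_2^{i,q}=H^i(V;H^q(A))\Longrightarrow H^{i+q}(\pi)$$
of \eqref{extension}, and the class of even degree
$$\Delta=\prod_{0\neq y\in H^1(V)}c(y)\in H^*(V).$$
The classes $c(y)$ generate a polynomial ring, over which $H^*(V)$ is a free module. So multiplication by $\Delta$ is injective on $H^*(V)$. On the other hand, every proper subgroup of $V$ lies in the kernel of some non-zero $y$, and $\Delta$ restricts to zero on it.

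The group $A$ is a product of copies of $\bZ/p$ indexed by $\Omega$. By the K\"unneth formula,
$$H^*(A)=\bigoplus_{T\subseteq\Omega}B_T,\qquad B_T=\bigotimes_{T}\widetilde H^*(\bZ/p),$$
and an element $v\in V$ carries $B_T$ onto $B_{vT}$. Suppose that $0<q<p^l$. The subsets $T$ which contribute to $H^q(A)$ satisfy $0<|T|\leq q<p^l$. No such subset is a union of orbits, so its stabilizer is a proper subgroup of $V$. Therefore $H^q(A)$ is a direct sum of modules induced from proper subgroups. By Shapiro's lemma, $\Delta$ annihilates the row $E_2^{*,q}$. It then annihilates the subquotients $E_r^{*,q}$ for all $r\geq 2$.

We claim that $E_r^{*,0}=H^*(V)$ for $2\leq r\leq p^l+1$. This is clear for $r=2$. Suppose that it holds for some $r\leq p^l$. The differential
$$E_r^{*,r-1}\to E_r^{*+r,0}$$
commutes with multiplication by $\Delta$, which is zero on the source and injective on the target. So this differential vanishes, and the claim holds for $r+1$.

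For $r>p^l$, the differential on the page $E_r$ reaches the bottom row only in degrees at least $r$. Hence $E_\infty^{i,0}=H^i(V)$ for $i\leq p^l$, as required.
\end{proof}

\begin{proof}[Proof of Theorem C]
The powers of $c(x)$ are non-zero in $H^*(V)$. By Lemma \ref{inflation}, we have $u^k\neq 0$ for $2k\leq p^l$.

We show by induction on $m\geq 0$ that $u^{p^m}$ restricts to zero on $\pi_U$, for every subgroup $U\subseteq V$ of rank $m+2$. For $m=0$ this follows from Lemma \ref{lift}, since $x$ is divisible by $p$ as a character of $\pi_U$. For $m>0$, choose a two-dimensional subspace $Y\subseteq H^1(U)\subseteq H^1(\pi_U)$. The kernel of each non-zero element of $Y$ is $\pi_{U'}$ for a subgroup $U'$ of rank $m+1$. Lemma \ref{norm}, applied to $G=\pi_U$ and $q=p^{m-1}$, gives the inductive step. The case $U=V$ says that $u^{p^l}=0$.
\end{proof}

\section{The Proof of Theorem A}\label{four}

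We return to the prime $2$. The first step is to compute the numbers $d_j$ for the groups just constructed.

\begin{proposition}\label{blocks}
Let $l\geq 2$ and $\pi=\pi(2,l)$. Then $W(\pi)=\{0,x^2\}$, and for $j\geq 4$ we have
$$d_j(\pi)=\begin{cases}1&\text{if } j\in\{4,8,\dots,2^l\},\\ 0&\text{otherwise.}\end{cases}$$
\end{proposition}

\begin{proof}
Suppose that $hgh^{-1}=g^{-1}$ in $\pi$. The images of $g$ and $h$ in $V$ lie in some subgroup $H$ of order $4$. Applying the homomorphism $x_H\colon\pi_H\to\bZ/4$ of Lemma \ref{lift}, we find that $2x_H(g)=0$. Hence $x(g)=0$.

Conversely, every element of $\ker x$ is represented by a pair $(a,v)$ with $v\in\la\tau\ra\times E$. After multiplying by $(-\mathbf 1,\tau)$ if necessary, we may take $v\in E$. So $\ker x$ is generated by the images of $A$ and $E$. These consist of elements of order at most $2$, which are real.

The real elements thus generate exactly $\ker x$. The only characters vanishing on them are $0$ and $x$, and so $W(\pi)=\{0,u\}$ with $u=x^2$. We showed in the proof of Theorem C that $u^{2^{l-1}}\neq 0$ and $u^{2^l}=0$. By Proposition \ref{dual}, the number $d_{2^i}(\pi)$ is $1$ for $2\leq i\leq l$ and $0$ for $i>l$. The other values of $j$ are covered by Theorem \ref{known}(i).
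\end{proof}

The second step is a bound for an arbitrary $2$-group.

\begin{proposition}\label{bound}
If $\pi$ is a finite $2$-group, then $\kappa^h_j(\pi)=0$ for all $j\geq 4$ with $4j>|\pi|$.
\end{proposition}

\begin{proof}
If $\pi$ is abelian, then $W(\pi)=0$ by Lemma \ref{formal}(ii), and so $\kappa^h_j(\pi)=0$ for all $j\geq 4$. We may therefore assume that $|\pi|=2^m$ with $m\geq 2$. We claim that
$$w^{2^{m-2}}=0\qquad\text{for all } w\in W(\pi).$$
This holds for abelian groups, and in particular for $m=2$. If $\pi$ is not abelian, then it is not cyclic, and $H^1(\pi)$ contains a two-dimensional subspace. By Lemma \ref{formal}(i) and induction on $m$, the class $w^{2^{m-3}}$ restricts to zero on every subgroup of index $2$. The claim now follows from Lemma \ref{norm}.

By Theorem \ref{known}(i) we need only consider $j=2^l$. The condition $4j>2^m$ means that $l-1\geq m-2$. So $w^{2^{l-1}}=0$ for all $w\in W(\pi)$, and Proposition \ref{dual} shows that $\kappa_j^h(\pi)=0$.
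\end{proof}

Now let $G$ be any finite group, with Sylow $2$-subgroup $S$. The map $H_j(S;\bF_2)\to H_j(G;\bF_2)$ is surjective, by the transfer. By naturality, $L^h_{j+2}(\bZ S)\to L^h_{j+2}(\bZ G)$ carries the image of $\kappa_j^h(S)$ onto the image of $\kappa^h_j(G)$. Condition (i) for $G$ follows from Theorem \ref{known}(i). By Theorem \ref{known}(ii), the image of $\kappa^h_{2^{l+1}}(S)$ is contained in that of $\kappa^h_{2^l}(S)$ for $l\geq 2$. The same then holds for $G$, which gives condition (ii). Proposition \ref{bound} gives the last assertion of Theorem A, and with it condition (iii).

Conversely, suppose that $(d_j)_{j\geq 4}$ satisfies (i), (ii) and (iii). The integers
$$e_l=d_{2^l}-d_{2^{l+1}},\qquad l\geq 2,$$
are non-negative, and almost all of them are zero. Put
$$G=\prod_{l\geq 2}\pi(2,l)^{e_l}.$$
By \eqref{extension}, this is an extension of one finite elementary abelian $2$-group by another. Lemma \ref{formal}(iii) and Proposition \ref{blocks} give
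$$d_{2^i}(G)=\sum_{l\geq i}e_l=d_{2^i}\qquad\text{for } i\geq 2,$$
and $d_j(G)=0$ for all other $j\geq 4$. Theorem A follows. \qed

\section{Examples}\label{five}

For the groups $\pi(2,l)$, the part of the surgery obstruction beyond the ordinary Arf invariant is a single characteristic number.

\begin{example}\label{number}
Let $\pi=\pi(2,l)$ with $l\geq 2$, and let $\theta\in L_2^h(\bZ\pi)$ be the non-zero element in the image of $\kappa_4^h$. By Theorem \ref{known}(ii) and Propositions \ref{dual} and \ref{blocks},
\begin{equation}\label{theta}
\kappa^h_{2^i}(z)=\la x^{2^i},z\ra\,\theta\qquad\text{for } i\geq 2,\ z\in H_{2^i}(\pi).
\end{equation}
The element $\theta$ maps to zero in $L_2(\bZ)$ by naturality, so it is independent of the ordinary Arf invariant. Let $f\colon N\to M$ be a degree one normal map of closed oriented $n$-manifolds, where $n\geq 6$, $n\equiv 2\pmod 4$ and $\pi_1M=\pi$. Formula \eqref{formula} shows that $f$ is normally cobordant to a homotopy equivalence if and only if its ordinary Arf invariant is zero and
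$$\bigl\la\,\phi^*(x^4+x^8+\dots+x^{2^l})\cup v_M^2\cup\hat f^*k,\ [M]\,\bigr\ra=0.$$
The higher codimensions produce no elements of $L^h_2(\bZ\pi)$ other than $\theta$. They are needed to decide whether a given normal map has obstruction $\theta$.
\end{example}

We now construct a normal map for which only the last term of this sum is non-zero.

\begin{proof}[Proof of Corollary B]
Put $j=2^l$ and $\pi=\pi(2,l)$. Choose $z\in H_j(\pi)$ with $\la x^j,z\ra=1$. By Thom's theorem, $z$ is represented by a map $P\to B\pi$ from a closed smooth $j$-manifold, which need not be orientable. Let $M_0$ be the sphere bundle of $\det(TP)\oplus\bR^{n-j}$. This is a closed orientable $n$-manifold with a map to $B\pi$, and it contains $P$ as a section. By surgeries on $0$-spheres and $1$-spheres we make it connected, with fundamental group mapping isomorphically to $\pi$. Since $P$ has codimension at least $2$, the surgeries can be performed away from $P$. We obtain a closed oriented $n$-manifold $M$ with $\pi_1M=\pi$, and a class $\bar z\in H_j(M)$ with $\phi_*\bar z=z$.

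Let $\alpha\in H^{n-j}(M)$ be the Poincar\'e dual of $\bar z$. The odd Wu classes of an oriented manifold vanish, so $v_M^2$ and its inverse are concentrated in degrees divisible by $4$. Since $n-j\equiv 2\pmod 4$, the class $v_M^{-2}\alpha$ is concentrated in degrees congruent to $2$ mod $4$. For the group structure coming from surgery there is an isomorphism
$$[M,\GTOP]\otimes\bZ_{(2)}\cong\bigoplus_{i\geq 1}H^{4i}(M;\bZ_{(2)})\oplus H^{4i-2}(M;\bF_2),$$
whose mod $2$ components are given by the classes $k_{4i-2}$ (see \cite{tw}). An odd multiple of any element on the left comes from $[M,\GTOP]$, and has the same mod $2$ components. So there is a map $\hat f\colon M\to\GTOP$ with $\hat f^*k=v_M^{-2}\alpha$. The corresponding normal map $f$ satisfies
$$\ARF(f)=\alpha\cap[M]=\bar z,$$
which proves (ii). By \eqref{formula} and \eqref{theta} we have $\sigma^h(f)=\kappa_j^h(z)=\theta\neq 0$, which proves (i).

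For (iii), let $Q$ be a quotient of a subgroup $K\subseteq\pi$, and let $f_K$ be the covering of $f$ belonging to $K$. Its Wu and Kervaire classes are pulled back from $M$, so $\ARF(f_K)$ is again concentrated in degree $j$. By \eqref{formula} and naturality, the obstruction of $f$ over $Q$ lies in the image of $\kappa^h_j(Q)$. This image is zero if $Q$ is abelian, by Lemma \ref{formal}(ii) and Proposition \ref{dual}.

Suppose instead that $Q$ has $r$ generators. As a subquotient of $\pi$, it has an elementary abelian normal subgroup $Q_0$ with elementary abelian quotient. We have $[Q:Q_0]\leq 2^r$, and so $Q_0$ is generated by at most $r2^r$ elements, by Schreier's lemma. If $r(2^r+1)\leq l$, it follows that $|Q|\leq 2^{r(2^r+1)}\leq j$. Hence $\kappa_j^h(Q)=0$ by Proposition \ref{bound}.
\end{proof}

\begin{remark}
We have not determined the least order of a group with $\kappa^h_{2^l}\neq 0$. Theorem A shows that it is at least $2^{l+2}$, whereas $\log_2|\pi(2,l)|$ grows like $8^l$. Already $\pi(2,2)$ has order $2^{144}$, which is much larger than the example in \cite{hu}. Our vanishing results concern surgery up to homotopy equivalence only, and we claim no such bound for the simple surgery obstructions.
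\end{remark}

\end{document}
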